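\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title[Infinite time bubbling in the half-harmonic map heat flow]{Infinite time bubbling in the half-harmonic map heat flow: classification and bubble towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long time behavior of the critical fractional heat flow
\[
u_t=-(-\Delta)^{\frac12}u+\Big(\frac1{2\pi}\int_\R\frac{|u(x)-u(y)|^2}{|x-y|^2}\,dy\Big)u,\qquad u(\cdot,t):\R\to\Sp^1,
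\]
for all sufficiently regular data of finite energy, with no assumption of symmetry or smallness. If $u_0=(\frac{x-i}{x+i})^ke^{i\varphi_0}$ has degree $k\ge1$, then in the energy space
\[
u(x,t)=e^{i\alpha(t)}\frac{R(x)-\zeta(t)}{R(x)-\bar\zeta(t)}+o(1)\quad\mbox{as}\quad t\to+\infty,
\]
where $R$ is a real rational function of degree $k$ which does not depend on $t$, and
\[
\im\zeta(t)=(\mu_*+o(1))\exp\Big(-\frac1\pi\int_1^t\frac{\varphi_0(x)-\varphi_0(-x)}{x}\,dx\Big).
\]
Infinite time blow-up does occur, but its rate is $\exp(o(\sqrt{\log t}))$, and forward bubble towers have at most two levels. For the backward problem we construct towers with any number of levels.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the behavior at infinite time of the half-harmonic map heat flow
\begin{equation}\label{eq1.1}
u_t=-\Lambda u+e(u)u,\qquad u(x,t)\in\Sp^1\subset\C,\quad x\in\R,
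\end{equation}
where $\Lambda=(-\Delta)^{\frac12}$ and
\[
\Lambda u(x)=\frac1\pi\,\mathrm{P.V.}\int_\R\frac{u(x)-u(y)}{|x-y|^2}\,dy,\qquad
e(u)(x)=\frac1{2\pi}\int_\R\frac{|u(x)-u(y)|^2}{|x-y|^2}\,dy.
\]
Among circle valued maps, \eqref{eq1.1} is the negative $L^2$-gradient flow of
\[
J(u):=\frac12\|u\|_{\dot H^{1/2}}^2=\frac12\int_\R e(u)\,dx,\qquad \frac d{dt}J(u(\cdot,t))=-\int_\R|u_t|^2\,dx.
\]
The scaling $u(\lambda x,\lambda t)$ preserves both the equation and $J$. Thus \eqref{eq1.1} is the geometric counterpart of the fractional heat equation with critical exponent
\begin{equation}\label{eq1.2}
u_t=-(-\Delta)^su+|u|^{\frac{4s}{n-2s}}u\quad\mbox{in}\quad\R^n.
\end{equation}
The steady states of \eqref{eq1.1} are the half-harmonic maps of Da Lio-Rivi\`ere \cite{DR}. By Millot-Sire \cite{MS}, those of finite energy are the Blaschke products
\begin{equation}\label{eq1.3}
e^{i\alpha}\prod_{j=1}^k\frac{x-z_j}{x-\bar z_j},\qquad \im z_j>0,
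\end{equation}
and their complex conjugates. The energy of \eqref{eq1.3} is $\pi k$. Each factor is a bubble with center $\re z_j$ and scale $\im z_j$.

For \eqref{eq1.2} with $s=1$ and $n\ge7$, del Pino-Musso-Wei \cite{DMW} found solutions which develop a tower of $k$ concentric bubbles as $t\to+\infty$, and Sun-Wei-Zhang \cite{SuWZ} found such towers as $t\to-\infty$. Cai-Wang-Wei-Yang \cite{CWWY} obtained both kinds of towers, for every $k$, when $0<s<1$ and $n>6s$. These constructions raise the converse problem of describing everything that a solution can do at infinite time.

Complete answers have been obtained for local equations under symmetry. Kim-Merle \cite{KM} treated bounded radial solutions of \eqref{eq1.2} for $s=1$, $n\ge7$, and the equivariant harmonic map flow of index at least three. For index two, Gustafson-Nakanishi-Tsai \cite{GNT} showed that the scale of a single bubble is dictated by the tail of the initial datum; see Jeong-Kim \cite{JK} for the recent classification in that case. Without symmetry, there is a continuous in time bubble decomposition for the harmonic map flow \cite{JLS}, and there are rigidity results for \eqref{eq1.2} with $s=1$ in specified scenarios \cite{KM2}.

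Much less has been established for \eqref{eq1.1}. On the circle, Wettstein \cite{W} and Struwe \cite{St} constructed global weak solutions. Struwe also proved convergence, away from finitely many bubbling points, along a suitable sequence of times. On the line, Sire-Wei-Zheng \cite{SWZ} studied solutions with $k$ bubbles concentrating at $k$ distinct points as $t\to+\infty$, and conjectured that there is no blow-up in finite time. These works leave open how many bubbles appear, whether they form towers, and which rates are possible.

We answer these questions. Let $\mathcal X$ be the set of maps $u:\R\to\Sp^1$ with $J(u)<\infty$ which are uniformly H\"older continuous with some exponent $\gamma>\frac12$. Every map in $H^{1/2}(\Sp^1;\Sp^1)$ can be written as $z^ke^{i\varphi}$ with $\varphi\in H^{1/2}(\Sp^1;\R)$, and its degree $k\in\mathbb Z$ is continuous for the $H^{1/2}$ topology \cite{BBM,BM}. By the conformal invariance of $J$, each $u_0\in\mathcal X$ therefore has the form
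\begin{equation}\label{eq1.4}
u_0(x)=\Big(\frac{x-i}{x+i}\Big)^ke^{i\varphi_0(x)},\qquad \varphi_0\in\dot H^{1/2}(\R;\R)\cap C(\R).
\end{equation}
Since $\bar u$ solves \eqref{eq1.1} whenever $u$ does, we may suppose $k\ge0$. Our main result reads as follows.

\begin{theorem}\label{th1.1}
Let $u_0\in\mathcal X$ be as in \eqref{eq1.4} with $k\ge0$. The solution of \eqref{eq1.1} with initial datum $u_0$ is smooth for all $t>0$, and as $t\to+\infty$
\begin{equation}\label{eq1.5}
J(u(t))\to\pi k,\qquad \|u_x(t)\|_{L^\infty}\le\exp\big(o(\sqrt{\log t})\big).
\end{equation}
If $k\ge1$, there are a rational function
\[
R(x)=x-\sum_{j=1}^{k-1}\frac{c_j}{x-b_j},\qquad c_j>0,\quad b_1<\dots<b_{k-1},
\]
and $C^1$ real functions $\alpha(t)$, $\xi(t)$ and $\mu(t)>0$, such that the half-harmonic maps
\[
U(x,t):=e^{i\alpha(t)}\frac{R(x)-\zeta(t)}{R(x)-\bar\zeta(t)},\qquad\zeta=\xi+i\mu,
\]
have the following properties.
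\begin{itemize}
\item[(i)] $\|u(t)-U(t)\|_{\dot H^{1/2}}\to0$ as $t\to+\infty$, and for every $\epsilon>0$
\begin{equation}\label{eq1.6}
|u(x,t)-U(x,t)|\le C_\epsilon|x|\,t^{-1+\epsilon},\qquad x\in\R,\quad t\ge1.
\end{equation}
\item[(ii)] The speed $v=|\dot\alpha|+|\dot\zeta|/\mu$ satisfies $tv(t)\to0$ and $\int_1^\infty tv(t)^2\,dt<\infty$.
\item[(iii)] For some constant $\mu_*>0$,
\begin{equation}\label{eq1.7}
\mu(t)=(\mu_*+o(1))\exp\Big(-\frac1\pi\int_1^t\frac{\varphi_0(x)-\varphi_0(-x)}x\,dx\Big).
\end{equation}
\item[(iv)] If $u_0$ differs from a constant by an $L^2$ function, then $u(t)$ converges in $\dot H^{1/2}$ to one half-harmonic map of degree $k$.
\end{itemize}
\end{theorem}

So all $k$ bubbles are driven by a single point $\zeta(t)$ of the upper half plane. Indeed, $U$ is the product \eqref{eq1.3} over the roots $z_j(t)$ of $R(z)=\zeta(t)$. This gives the list of all bubbling patterns.

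\begin{theorem}\label{th1.2}
Let $k\ge1$ and $t_n\to+\infty$. Along a subsequence, and after relabeling the $z_j$, one of the following holds.
\begin{itemize}
\item[(a)] $\zeta(t_n)$ converges in the open half plane, and $u(t_n)$ converges in $\dot H^{1/2}$.
\item[(b)] $\zeta(t_n)\to\xi_*\in\R$. Then $z_j\to x_j$, where $x_1,\dots,x_k$ are the $k$ distinct real roots of $R=\xi_*$, and $\im z_j=(1+o(1))\mu/R'(x_j)$.
\item[(c)] $|\zeta(t_n)|\to\infty$. Then $z_j\to b_j$ and $\im z_j=(c_j+o(1))\mu/|\zeta|^2$ for $j<k$, while $z_k-\zeta\to0$ and $\im z_k=(1+o(1))\mu$.
\end{itemize}
Conversely, for every $k\ge1$ and every smooth real function $\ell$ with $\ell'\in H^2(\R)$, there is a solution of degree $k$ for which $R$ is odd, $\xi\equiv0$ and $\mu(t)=(\mu_*+o(1))e^{\ell(\log t)}$.
\end{theorem}

In particular two bubbles never concentrate at the same point, and there is no forward tower with three levels. Towers with two levels exist. For $k=2$ and $\ell\to+\infty$ we have $R=x-c_1/x$, and $U$ consists of two concentric bubbles with scales $\mu_1\to\infty$ and $\mu_2=c_1/\mu_1$.

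The backward problem behaves very differently.

\begin{theorem}\label{th1.3}
For every $k\ge2$, equation \eqref{eq1.1} has a smooth solution on $\R\times(-\infty,0]$ of the form
\begin{equation}\label{eq1.8}
u(x,t)=\prod_{j=1}^k\Big(\frac{x-i\mu_j(t)}{x+i\mu_j(t)}\Big)^{(-1)^{j-1}},
\end{equation}
such that, as $t\to-\infty$,
\[
\mu_1\to1,\qquad\frac{\mu_{j+1}}{\mu_j}\to0,\qquad \log\frac1{\mu_{j+1}(t)}=(4+o(1))\int_t^0\frac{d\tau}{\mu_j(\tau)},\qquad j=1,\dots,k-1.
\]
\end{theorem}

\begin{remark}\label{r1.4}
The bound in \eqref{eq1.5} is nearly attained. If $\ell(\tau)=-\sqrt\tau/\log\tau$ for large $\tau$, then Theorem \ref{th1.2} and \eqref{eq1.6} give a solution with $\|u_x(t)\|_{L^\infty}\gtrsim\exp(\sqrt{\log t}/\log\log t)$. On the other hand, the main theorem of \cite{SWZ} asserts concentration at an exponential rate. By \eqref{eq1.5}, that rate is impossible for any solution which belongs to $\mathcal X$ at some time.
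\end{remark}

\begin{remark}\label{r1.5}
Global existence in $\mathcal X$, in agreement with the conjecture of \cite{SWZ}, is an intermediate step of our proof. Formula \eqref{eq1.7} is the analogue of the scale formula of \cite{GNT}, which concerns equivariant maps near one bubble. Our argument uses the target $\Sp^1$ in an essential way, and we make no claim about other targets or about \eqref{eq1.2}. We also do not classify the ancient solutions.
\end{remark}

The proof does not use gluing, and we never linearize around a sum of bubbles. In Section 2 we write \eqref{eq1.1} as a Riccati equation in time, whose only coefficient is the negative frequency part $\beta$ of $\Lambda u$. In Sections 3 and 4 we show that $\beta$ decays like a solution of the linear equation, however concentrated $u$ may be. In Section 5 we integrate the Riccati equation and prove Theorems \ref{th1.1} and \ref{th1.2}. Section 6 treats the backward problem. Two technical points are postponed to Appendices A and B. There are two main difficulties.
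\begin{itemize}
\item[(1)] The energy cannot prevent a bubble and an oppositely oriented bubble from coexisting at very different scales or positions. We exclude this by a second Lyapunov functional, the Fredholm determinant of $1-\Gamma_u^*\Gamma_u$, where $\Gamma_u$ is the Hankel operator with symbol $u$. Its dissipation controls $\|\beta\|_{L^2}^2$ for large data.
\item[(2)] The set of $k$-bubble configurations is not compact, and the parameters need not converge. We therefore follow a holomorphic function $F$ with $u=\bar F/F$, which solves a linear equation. Up to one real-linear map of $\C$, it converges to a polynomial of degree $k$.
\end{itemize}
The determinant in (1) is the one which occurs in the Geronimo-Case and Borodin-Okounkov formula for Toeplitz determinants \cite{BO}. The Schmidt pairs of Hankel operators are classical \cite{P}, and G\'erard-Lenzmann \cite{GL} used these operators for the half-wave maps equation, the Hamiltonian relative of \eqref{eq1.1}. For that equation, pole dynamics were found in \cite{BKL}. The idea of estimating separately the anti-holomorphic part of an almost holomorphic flow goes back to Topping \cite{T}.

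We close with some notation. We write $a\lesssim b$ if $a\le Cb$, where $C$ may depend on $u_0$. The norm $\|\cdot\|$ is that of $L^2(\R)$, and $\hat f(\eta)=\int fe^{-i\eta x}dx$. The spectrum of $f$ is the support of $\hat f$. We denote by $\Pi_\pm$ the projections onto the spaces $L^2_\pm$ of functions with spectrum in $\pm[0,\infty)$, and by $\Pi_{<-r}$ the projection onto frequencies less than $-r$. The Hilbert transform $\HH$ has symbol $-i\operatorname{sgn}\eta$, so that $\im f=\HH\re f$ for $f\in L^2_+$. Finally, $\mathcal P_y(x)=\frac y{\pi(x^2+y^2)}$ is the Poisson kernel.

\section{The Riccati equation and the factorization}
By Lemma \ref{lea.1} there is a maximal solution on an interval $[0,T)$, smooth for $t>0$, and its degree is constant. Write $u=e^{i\theta}$. For $\tau>0$ the phase of $u(\tau)$ differs from that of $u_0$ by $\int_0^\tau\theta_t\,dt\in L^2(\R)$. This changes the integral in \eqref{eq1.7} by a convergent one. After a shift of time we may thus assume that $u$ is smooth up to $t=0$, and that $u_x$ and $u_t$ are continuous in $t$ with values in $H^m$ for every $m$. Then
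\[
u=\Big(\frac{x-i}{x+i}\Big)^ke^{i\varphi},\qquad\varphi(t)=\varphi_0+\int_0^t\theta_t\,dt\in\dot H^{1/2}.
\]

We define
\[
\beta:=\Pi_-\Lambda u=\tfrac12(\Lambda u+iu_x),\qquad u_r:=\Pi_{<-r}u\quad(r>0),\qquad e_-(x):=\int_0^\infty|u_r(x)|^2\,dr.
\]
Let $e_+$ be the function $e_-$ associated with $\bar u$. Note that $u_r\in H^m$ for all $m$, and that $u-u_r$ is bounded with spectrum in $[-r,\infty)$. Hardy's inequality, applied to $|u_r(x)|\le\int_r^\infty|\hat u(-\eta)|\,d\eta$, gives
\begin{equation}\label{eq2.1}
\|e_-\|_{L^\infty}\lesssim\|\beta\|^2,\qquad\|\partial_xe_-\|_{L^\infty}\lesssim\|\beta\|\,\|\beta_x\|.
\end{equation}

\begin{lemma}\label{le2.1}
We have $e(u)=e_++e_-$ and
\begin{gather}
u_t=-\beta+\bar\beta u^2,\qquad\theta_t=2\im(u\bar\beta),\label{eq2.2}\\
\HH\theta_t=2e_--2\re(u\bar\beta)=\theta_x-e_++e_-.\label{eq2.3}
\end{gather}
\end{lemma}
\begin{proof}
At the frequency $-r<0$, the Fourier transform of $y\mapsto(u(x+y)-u(x))/y$ equals $-2\pi i\,u_r(x)$. There is a similar formula for positive frequencies, so $e=e_++e_-$ by Plancherel's theorem. Equation \eqref{eq1.1} says that $\bar u\Lambda u=e-i\theta_t$, and $\bar uu_x=i\theta_x$. Hence
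\[
2u\bar\beta=e-\theta_x+i\theta_t,
\]
which gives \eqref{eq2.2}. Since $\int_0^\infty u_r\,dr=\beta$ in $L^2$, we have
\[
u\bar\beta-e_-=\int_0^\infty(u-u_r)\bar u_r\,dr.
\]
The two factors of the integrand have spectrum in $[-r,\infty)$ and in $[r,\infty)$. Therefore $u\bar\beta-e_-\in L^2_+$, and \eqref{eq2.3} follows.
\end{proof}

For $\im z\ge0$ let
\[
G(z,0)=\varphi_0(0)+\frac1\pi\int_0^\infty(e^{iz\eta}-1)\hat\varphi_0(\eta)\,d\eta,
\]
and obtain $G(z,t)$ by adding the holomorphic extension of $\int_0^t(\theta_t+i\HH\theta_t)\,dt$. Then $\re G=\varphi$ on $\R$. Since $\varphi\in\dot H^{1/2}\cap\dot H^1$, the Cauchy-Schwarz inequality gives $|G(z,t)|\le C(t)\sqrt{\log(2+|z|)}$. We set
\[
F(z,t):=(z+i)^ke^{-iG(z,t)/2}.
\]
This function is holomorphic in the upper half plane and has no zeros for $\im z\ge0$. For each fixed $t$,
\begin{equation}\label{eq2.4}
u=\bar F/F\quad\mbox{on }\R,\qquad|F(z,t)|=|z|^{k+o(1)}\quad\mbox{as }|z|\to\infty.
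\end{equation}
In particular $F$ and $1/F$ are tempered distributions with spectrum in $[0,\infty)$. On $\R$ we have $F_t/F=\frac12(\HH\theta_t-i\theta_t)=e_--u\bar\beta$ by Lemma \ref{le2.1}, that is,
\begin{equation}\label{eq2.5}
F_t=e_-F-\bar\beta\bar F.
\end{equation}

\begin{lemma}\label{le2.2}
If $f\in L^2_+$ and $uf\in L^2_-$, then $f=0$. The space $\mathcal K:=\{g\in L^2_+:\bar ug\in L^2_-\}$ consists of the functions $q/F$, where $q$ is a polynomial of degree less than $k$.
\end{lemma}
\begin{proof}
In the first case $f/F=(uf)/\bar F$ has spectrum in both half lines, so it is a polynomial $q$. Since $qF\in L^2$, \eqref{eq2.4} forces $q=0$. In the second case $gF=(\bar ug)\bar F$ is a polynomial for the same reason. By \eqref{eq2.4}, $q/F\in L^2$ exactly when $\deg q<k$. For such $q$ we have $q/F\in L^2_+$ and $\bar uq/F=q/\bar F\in L^2_-$.
\end{proof}

Applying the Gram-Schmidt process to real polynomials, we obtain an orthonormal basis $h_1,\dots,h_k$ of $\mathcal K$ with $\bar uh_a=\bar h_a$. These functions are bounded. We put
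\begin{equation}\label{eq2.6}
\kappa(x):=\sum_{a=1}^k|h_a(x)|^2=\sup_{0\ne q,\ \deg q<k}\frac{|q(x)/F(x)|^2}{\|q/F\|^2},\qquad\int_\R\kappa\,dx=k,
\end{equation}
with $\kappa=0$ if $k=0$.

\section{A monotone determinant}
Let $\Gamma=\Gamma_u:L^2_+\to L^2_-$ be the Hankel operator $\Gamma f=\Pi_-(uf)$. Then
\[
\Gamma f(x)=\frac1{2\pi}\int_0^\infty\hat f(r)e^{irx}u_r(x)\,dr.
\]
Consequently, for any orthonormal basis $(f_j)$ of $L^2_+$,
\begin{equation}\label{eq3.1}
2\pi\sum_j|\Gamma f_j(x)|^2=e_-(x).
\end{equation}
So $\Gamma$ is a Hilbert-Schmidt operator, with norm controlled by the $\dot H^{1/2}$ norm of its symbol. Clearly $\|\Gamma\|\le1$. By compactness and Lemma \ref{le2.2}, in fact $\|\Gamma\|<1$. We can therefore define
\[
\DD(u):=-\log\det(1-\Gamma^*\Gamma)\in[0,\infty),\qquad\mbox{and we note that}\quad1-\|\Gamma\|^2\ge e^{-\DD(u)}.
\]

The compact bilinear form $(f,g)\mapsto\int ufg\,dx$ on $L^2_+$ is symmetric. By the Takagi decomposition there is an orthonormal basis $(f_j)$ with $\Gamma f_j=s_j\bar f_j$ and $0\le s_j<1$. Put $\sigma_j=\sqrt{1-s_j^2}$ and $g_j=\Pi_+(uf_j)/\sigma_j$. The $g_j$ are orthonormal and span the closed range of $\Pi_+u\Pi_+$, whose orthogonal complement in $L^2_+$ is $\mathcal K$. Hence the $g_j$ and the $h_a$ together form an orthonormal basis of $L^2_+$. We have
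\begin{equation}\label{eq3.2}
uf_j=\sigma_jg_j+s_j\bar f_j,\qquad\bar ug_j=\sigma_jf_j-s_j\bar g_j.
\end{equation}
The first identity is the definition of $g_j$. To get the second, conjugate the first, multiply by $u$, and use the first again. Taking moduli in the first identity, we find
\begin{equation}\label{eq3.3}
D_j:=|g_j|^2-|f_j|^2=-\frac{2s_j}{\sigma_j}\re(f_jg_j),\qquad\frac{1-s_j}{1+s_j}|f_j|^2\le|g_j|^2\le\frac{1+s_j}{1-s_j}|f_j|^2.
\end{equation}
Formula \eqref{eq3.1}, applied to $u$ and to $\bar u$, gives
\[
e_-=2\pi\sum_js_j^2|f_j|^2,\qquad\tilde e_+:=e_+-2\pi\kappa=2\pi\sum_js_j^2|g_j|^2.
\]
Together with \eqref{eq3.3}, this yields the pointwise comparison
\begin{equation}\label{eq3.4}
\tfrac14e^{-\DD(u)}e_-\le\tilde e_+\le4e^{\DD(u)}e_-.
\end{equation}

\begin{proposition}\label{pro3.1}
Along the flow,
\begin{equation}\label{eq3.5}
\frac d{dt}\DD(u)=-\frac1{2\pi}\Big(\|\theta_t\|^2+2\int_\R\tilde e_+e_-\,dx\Big).
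\end{equation}
Moreover $\int_0^T\|\beta(t)\|^2\,dt\le C$, where $C$ depends only on $\DD(u(0))$.
\end{proposition}
\begin{proof}
The map $t\mapsto\Gamma_{u(t)}$ is $C^1$ in the Hilbert-Schmidt norm. Hence
\[
\frac d{dt}\DD=2\re\Tr\big((1-\Gamma^*\Gamma)^{-1}\Gamma^*\Gamma_{u_t}\big)=\sum_j\frac{2s_j}{\sigma_j^2}\re\int u_tf_j^2\,dx.
\]
By \eqref{eq3.2}, $u_tf_j^2=i\theta_t(\sigma_jf_jg_j+s_j|f_j|^2)$. If $s_j>0$, then $f_j$ is bounded by \eqref{eq3.1}, so $f_jg_j\in L^2_+$. Using \eqref{eq3.3} and the trace formula of Lemma \ref{leb.1}, we get
\begin{equation}\label{eq3.6}
\frac d{dt}\DD=-\sum_j\frac{2s_j}{\sigma_j}\int\theta_t\im(f_jg_j)=-\sum_j\int D_j\,\HH\theta_t=-\frac1{2\pi}\int(\theta_x-2\pi\kappa)\HH\theta_t.
\end{equation}

We compute the two terms on the right. First,
\[
\|\theta_x\|^2=\|u_x\|^2=\|\Lambda u\|^2=\|e_++e_-\|^2+\|\theta_t\|^2.
\]
By \eqref{eq2.3} we also have $\|\theta_x-\HH\theta_t\|^2=\|e_+-e_-\|^2$. Subtracting, we obtain
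\[
\int\theta_x\HH\theta_t=\|\theta_t\|^2+2\int e_+e_-.
\]
Second, $\int|h_a|^2u\bar\beta=\int h_a^2\bar\beta=0$, because $h_a^2$ and $\bar\beta$ both lie in $L^2_+$. So \eqref{eq2.3} gives
\[
\int\kappa\,\HH\theta_t=2\int\kappa e_-.
\]
Inserting these two identities in \eqref{eq3.6} proves \eqref{eq3.5}.

Finally, by Lemma \ref{le2.1},
\[
4\|\beta\|^2=\|2e_--\HH\theta_t\|^2+\|\theta_t\|^2\le8\|e_-\|^2+3\|\theta_t\|^2.
\]
Since $\DD$ is nonincreasing, \eqref{eq3.4} and \eqref{eq3.5} bound the right hand side by $-C\frac d{dt}\DD$. We integrate in time and use $\DD\ge0$.
\end{proof}

From now on \eqref{eq3.4} holds with constants independent of $t$.

\section{The estimates for the negative frequencies}
For integers $j\ge0$ let
\[
N_j(t):=\frac1{2\pi}\int_{-\infty}^0|\eta|^{j+1}|\hat u(\eta,t)|^2\,d\eta.
\]
Thus $N_0=\int e_-\,dx$, $N_1=\|\beta\|^2$ and $N_3=\|\beta_x\|^2$. The following inequality contains no derivative of the positive frequency part of $u$.

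\begin{lemma}\label{le4.1}
For every $j\ge0$,
\begin{equation}\label{eq4.1}
\|\Lambda^{j/2}\Pi_-(u^2\bar\beta)\|^2\lesssim N_1N_j,\qquad\dot N_j+N_{j+1}\le C_jN_1N_j.
\end{equation}
\end{lemma}
\begin{proof}
Write $u^2=u_r(2u-u_r)+(u-u_r)^2$. The last term has spectrum in $[-2r,\infty)$. Moreover $\|u_r\|_{L^4}^2\lesssim\|u_r\|\,\|u_r\|_{\dot H^{1/2}}\lesssim\|u_r\|$, since the energy is bounded. Therefore
\[
\|\Pi_{<-2r}(u^2)\|\lesssim\|u_r\|.
\]
As $\bar\beta\in L^2_+$, the Fourier transforms of $u^2\bar\beta$ and of $\Pi_{<-2r}(u^2)\,\bar\beta$ agree on $(-\infty,-2r)$. The latter is bounded by $C\|u_r\|\,\|\beta\|$. It follows that
\[
\|\Lambda^{j/2}\Pi_-(u^2\bar\beta)\|^2\lesssim N_1\int_0^\infty r^j\|u_r\|^2\,dr\lesssim N_1N_j.
\]
By \eqref{eq2.2}, $\Pi_-u_t=-\beta+\Pi_-(u^2\bar\beta)$. Hence
\[
\tfrac12\dot N_j+N_{j+1}\le N_{j+1}^{1/2}\,\|\Lambda^{j/2}\Pi_-(u^2\bar\beta)\|,
\]
and Young's inequality completes the proof.
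\end{proof}

\begin{proposition}\label{pro4.2}
We have $T=+\infty$ and \eqref{eq1.5} holds. In addition,
\begin{gather}
t\|\beta\|^2+t\|\beta\|_{L^\infty}\to0,\qquad\int_0^\infty\big(t\|\beta\|_{L^\infty}^2+\|e_-\|_{L^\infty}\big)\,dt<\infty,\label{eq4.2}\\
\|\beta_x\|_{L^\infty}+\|\partial_xe_-\|_{L^\infty}\lesssim(1+t)^{-2}.\label{eq4.3}
\end{gather}
In particular
\begin{equation}\label{eq4.4}
A(t):=\int_0^t\big(\|\beta\|_{L^\infty}+\|e_-\|_{L^\infty}\big)\,dt=o(\sqrt{\log t}).
\end{equation}
\end{proposition}
\begin{proof}
Let $\tau=1+t$. By Lemma \ref{le4.1},
\begin{equation}\label{eq4.5}
\frac d{dt}(\tau^jN_j)+\tau^jN_{j+1}\le j\tau^{j-1}N_j+C_jN_1\,\tau^jN_j.
\end{equation}
Proposition \ref{pro3.1} gives $\int_0^TN_1\,dt<\infty$. Gronwall's inequality and induction on $j$ then show that
\begin{equation}\label{eq4.6}
\sup_{[0,T)}\tau^jN_j+\int_0^T\tau^{j-1}N_j\,dt<\infty\qquad\mbox{for all }j\ge1.
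\end{equation}
We have $\|\beta\|_{L^\infty}^4\lesssim N_1N_3$ and $\|\beta_x\|_{L^\infty}^4\lesssim N_3N_5$. With \eqref{eq2.1}, this gives \eqref{eq4.3} and the integral bound in \eqref{eq4.2} on $[0,T)$. Differentiating \eqref{eq2.2} in $x$, we get $\partial_t|u_x|\le2|\beta_x|+2|\beta||u_x|$. So
\[
\|u_x(t)\|_{L^\infty}\lesssim e^{2A(t)},
\]
and $T=+\infty$ by Lemma \ref{lea.1}.

By \eqref{eq4.5} and \eqref{eq4.6}, the derivative of $\tau^jN_j$ is bounded above by an integrable function. Hence $\tau^jN_j$ has a limit, and the limit is zero because $\int\tau^{j-1}N_j\,dt<\infty$. This completes \eqref{eq4.2}. Estimate \eqref{eq4.4} follows from \eqref{eq4.2} by the Cauchy-Schwarz inequality on $[t_0,t]$ with $t_0$ large. It implies the gradient bound in \eqref{eq1.5}.

It remains to find the limit of the energy. The frequencies $\eta<-1/t$ contribute at most $tN_1(t)\to0$ to $N_0(t)$. For fixed $t_0$, the other frequencies contribute at most
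\[
o(1)+\frac2t\|u(t)-u(t_0)\|^2\le o(1)+2\int_{t_0}^\infty\|u_t\|^2\,dt.
\]
The last integral tends to zero as $t_0\to\infty$, so $N_0(t)\to0$. By \eqref{eq2.6} and \eqref{eq3.4},
\[
2J(u)=\int(2\pi\kappa+\tilde e_++e_-)\,dx=2\pi k+O(N_0)\to2\pi k.\qedhere
\]
\end{proof}

\section{The forward problem}
In this section $k\ge1$ and $\epsilon>0$ is arbitrarily small. By \eqref{eq4.4}, every fixed power of $e^{A(t)}$ is $O(t^\epsilon)$ for $t\ge1$.

\begin{proof}[Proof of Theorem \ref{th1.1}]
Smoothness and \eqref{eq1.5} were obtained in Proposition \ref{pro4.2}. We prove (i)-(iv) in six steps.

\medskip\noindent\textbf{Step 1. The limit of $F$.}
Let $L(x,t)$ be the real-linear map $w\mapsto e_-(x,t)w-\bar\beta(x,t)\bar w$ of $\C$. Then \eqref{eq2.5} reads $F_t=LF$. Define the real-linear maps $M(t)$ by
\[
\dot M=L(0,t)M,\qquad M(0)=\mathrm{Id}.
\]
We have
\begin{equation}\label{eq5.1}
\|M(t)^{\pm1}\|\le e^{A(t)},\qquad e^{-A(t)}\le\frac{|F(x,t)|}{|F(x,0)|}\le e^{A(t)}\quad(x\in\R).
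\end{equation}
By \eqref{eq4.2}, $\det M(t)=\exp(2\int_0^te_-(0,\tau)\,d\tau)$ has a finite positive limit. By \eqref{eq4.3},
\[
|\partial_t(M^{-1}F)|=|M^{-1}(L(x,t)-L(0,t))F|\lesssim|x|(1+t)^{-2}e^{2A(t)}|F(x,0)|.
\]
Hence $M(t)^{-1}F(x,t)$ converges to a continuous function $F_\infty(x)$, with error $O(|x|t^{-1+\epsilon}|F(x,0)|)$. Set $p(x,t):=M(t)F_\infty(x)$. Using \eqref{eq5.1} again, we obtain
\begin{equation}\label{eq5.2}
\Big|\frac{p(x,t)}{F(x,t)}-1\Big|\le C_\epsilon|x|t^{-1+\epsilon},\qquad x\in\R,\quad t\ge1.
\end{equation}
For large $|x|$ take $t=x^2$. Then \eqref{eq2.4}, \eqref{eq5.1} and \eqref{eq5.2} give
\begin{equation}\label{eq5.3}
|F_\infty(x)|=|x|^{k+o(1)}\quad\mbox{as }|x|\to\infty.
\end{equation}

\medskip\noindent\textbf{Step 2. $F_\infty$ is a polynomial of degree $k$.}
Let $\psi$ be a Schwartz function with spectrum in $[r,\infty)$, where $r>0$. Then $\psi F\in L^1\cap L^2$ has spectrum in $[r,\infty)$. Therefore
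\[
\int\psi F\,dx=0,\qquad\Big|\int\psi\bar F\,dx\Big|=\Big|\int u\,\psi F\,dx\Big|=\Big|\int u_r\,\psi F\,dx\Big|\le\frac{\|\beta\|}r\|\psi F\|\lesssim t^{-\frac12+\epsilon}.
\]
The function $M^{-1}F$ and its conjugate are linear combinations of $F$ and $\bar F$, with coefficients that are independent of $x$ and of size $O(t^\epsilon)$. Letting $t\to\infty$, we find $\int\psi F_\infty=\int\psi\bar F_\infty=0$. Thus the spectrum of $F_\infty$ is $\{0\}$, and $F_\infty$ is a polynomial. Its degree is $k$ by \eqref{eq5.3}.

\medskip\noindent\textbf{Step 3. The profile.}
Write $F_\infty=a_\infty(P+iS)$, where $a_\infty\in\C\setminus\{0\}$, $P$ and $S$ are real polynomials, $P$ is monic of degree $k$, and $\deg S<k$. Then
\begin{equation}\label{eq5.4}
p=a(t)\big(P-\bar\zeta(t)S\big),\qquad a(t):=M(t)a_\infty,\qquad-\bar\zeta(t):=\frac{M(t)(ia_\infty)}{M(t)a_\infty},
\end{equation}
and
\begin{equation}\label{eq5.5}
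\im\zeta(t)=\frac{|a_\infty|^2\det M(t)}{|a(t)|^2}>0.
\end{equation}
By \eqref{eq5.1} and \eqref{eq5.4}, all zeros of $p(\cdot,t)$ have modulus $O(t^\epsilon)$. The function $(p/F-1)/(z+i)$ is holomorphic in the upper half plane, and tends to zero at infinity by \eqref{eq2.4}. The maximum principle and \eqref{eq5.2} give
\begin{equation}\label{eq5.6}
\Big|\frac{p(z,t)}{F(z,t)}-1\Big|\le C_\epsilon|z+i|\,t^{-1+\epsilon},\qquad\im z\ge0.
\end{equation}
So for large $t$ all $k$ zeros of $p$ lie in the open lower half plane. Consequently
\[
B:=\frac{P-\zeta S}{P-\bar\zeta S}
\]
is a Blaschke product of degree $k$ with $B(\infty)=1$. The real rational function $R:=P/S=(\zeta-\bar\zeta B)/(1-B)$ is independent of $t$. It has degree $k$, has a pole at infinity, and maps the upper half plane into itself. Hence
\[
R(x)=c_0x+b_0-\sum_{j=1}^{k-1}\frac{c_j}{x-b_j}
\]
with $c_0,\dots,c_{k-1}>0$, $b_0\in\R$, and distinct real $b_1,\dots,b_{k-1}$. We replace $R$ and $\zeta$ by $(R-b_0)/c_0$ and $(\zeta-b_0)/c_0$. This leaves $B$ and $|\dot\zeta|/\im\zeta$ unchanged, and multiplies $\im\zeta$ by a constant.

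With $e^{i\alpha}:=\bar a/a$ we have $U=\bar p/p$. Since $u=\bar F/F$, \eqref{eq1.6} follows from \eqref{eq5.2}. Both $M(t)a_\infty$ and $M(t)(ia_\infty)$ solve $\dot w=L(0,t)w$, and a direct computation gives
\begin{equation}\label{eq5.7}
|\dot\alpha|\le2|\beta(0,t)|,\qquad|\dot\zeta|=2|\beta(0,t)|\im\zeta.
\end{equation}
Thus (ii) follows from \eqref{eq4.2}.

\medskip\noindent\textbf{Step 4. Convergence in the energy space.}
Since $U$ has the form \eqref{eq1.3}, we have $\Lambda U=-iU_x=\rho U$, where
\[
\rho(x)=\sum_{j=1}^k\frac{2\im z_j}{|x-z_j|^2},\qquad\int_\R\rho\,dx=2\pi k.
\]
Expanding the square, we get
\[
\|u-U\|_{\dot H^{1/2}}^2=2J(u)+2\pi k-2\int\rho\re(\bar uU)\,dx=2J(u)-2\pi k+\int\rho\,|u-U|^2\,dx.
\]
As $|z_j|\lesssim t^\epsilon$, the integral of $\rho$ over $\{|x|>\sqrt t\}$ tends to zero. On $\{|x|\le\sqrt t\}$ we use \eqref{eq1.6}. Since $J(u)\to\pi k$, this proves (i).

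\medskip\noindent\textbf{Step 5. The scale.}
Let $V=\log|F|^2$ and $y=\sqrt t$. By \eqref{eq5.6} and the bound on the zeros of $p$,
\begin{equation}\label{eq5.8}
\log|a(t)|^2=V(iy,t)-2k\log y+o(1).
\end{equation}
The definition of $F$ and the Cauchy-Riemann equations give, for $\lambda>0$,
\[
\partial_tV(i\lambda,t)=(\mathcal P_\lambda*\HH\theta_t)(0),\qquad\partial_\lambda\big[V(i\lambda,t)\big]=(\mathcal P_\lambda*\theta_x)(0).
\]
We differentiate $V(i(y+t-\tau),\tau)$ in $\tau$ and use \eqref{eq2.3}. This yields
\begin{equation}\label{eq5.9}
V(iy,t)=V(i(y+t),0)-\int_0^t\big(\mathcal P_{y+t-\tau}*(2\pi\kappa+\tilde e_+-e_-)(\tau)\big)(0)\,d\tau.
\end{equation}
By \eqref{eq3.4}, the part of the integrand which comes from $\tilde e_+-e_-$ is at most
\[
C\min\big\{\|e_-(\tau)\|_{L^\infty},\,y^{-1}\big\}.
\]
Its integral tends to zero by \eqref{eq4.2} and dominated convergence. Next, \eqref{eq2.4}, \eqref{eq2.6} and \eqref{eq5.1} show that for $\tau\le t$
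\[
\kappa(x,\tau)\le e^{4A(t)}\kappa(x,0)\lesssim t^\epsilon(1+|x|)^{-3/2}.
\]
Therefore, for $\lambda\ge y$,
\[
(\mathcal P_\lambda*2\pi\kappa)(0)=\frac{2k}\lambda-\frac2\lambda\int\frac{x^2\kappa}{x^2+\lambda^2}\,dx=\frac{2k}\lambda+O(t^\epsilon\lambda^{-3/2}).
\]
So the integral in \eqref{eq5.9} equals $2k\log\frac{y+t}y+o(1)$. Combining this with \eqref{eq5.8}, we obtain
\begin{equation}\label{eq5.10}
\log|a(t)|^2=V(i(y+t),0)-2k\log(y+t)+o(1)=\im G(i(y+t),0)+o(1).
\end{equation}

Put $\phi(x)=\varphi_0(x)-\varphi_0(-x)$. The conjugate Poisson formula gives
\[
\im G(i\lambda,0)-\im G(i,0)=\frac1\pi\int_0^\infty\phi(x)\Big(\frac{x^2}{x^2+1}-\frac{x^2}{x^2+\lambda^2}\Big)\frac{dx}x.
\]
Since $\phi\in\dot H^{1/2}$ is odd, both integrals $\iint_{x,x'>0}|\phi(x)\pm\phi(x')|^2(x+x')^{-2}\,dx\,dx'$ are finite. Hence $\phi\in L^2((0,\infty),dx/x)$. In this space the functions $\frac{x^2}{x^2+\lambda^2}-1_{\{x>\lambda\}}$ converge weakly to zero as $\lambda\to\infty$, and $\int_t^{t+y}\phi\,dx/x\to0$. It follows from \eqref{eq5.10} that
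\[
\log|a(t)|^2=\frac1\pi\int_1^t\phi(x)\frac{dx}x+\mbox{const}+o(1).
\]
In view of \eqref{eq5.5} and the convergence of $\det M$, this is \eqref{eq1.7}.

\medskip\noindent\textbf{Step 6. Localized data.}
Suppose that $u_0$ differs from a constant by an $L^2$ function. The same is then true of $u(t)$, so $N_{-1}:=\frac1{2\pi}\int_{\eta<0}|\hat u|^2\,d\eta$ is finite. The first estimate in \eqref{eq4.1} with $j=0$ gives
\[
\tfrac12\dot N_{-1}+N_0\lesssim(N_{-1}N_1N_0)^{1/2},\qquad\mbox{hence}\qquad\dot N_{-1}+N_0\le CN_1N_{-1}.
\]
So $\int_0^\infty N_0\,dt<\infty$. We repeat the induction which led to \eqref{eq4.6}, starting from $j=0$ and using the weights $(1+t)^{j+1}$. It gives $N_j\lesssim(1+t)^{-j-1}$, and therefore $\|\beta\|_{L^\infty}\lesssim(1+t)^{-3/2}$. By \eqref{eq5.7}, $\alpha$ converges and $\zeta$ converges in the open half plane. Now (iv) follows from (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1.2}]
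Pass to a subsequence along which $e^{i\alpha}$ converges, and $\zeta$ converges in the closed half plane or tends to infinity. Case (a) follows from Theorem \ref{th1.1}(i).

We have $R'>0$ on $\R\setminus\{b_1,\dots,b_{k-1}\}$, and $R$ maps each of the $k$ components of this set onto $\R$. Near each root of $R=\xi_*$ the inverse of $R$ is holomorphic and real on the real axis. This gives (b). For (c) we apply the same argument near $b_j$ to $-1/R=(x-b_j)/c_j+O((x-b_j)^2)$, noting that $\im(-1/\zeta)=\mu/|\zeta|^2$. The last root is $z_k=\zeta+g(1/\zeta)$, where $g$ is holomorphic near $0$, real on the real axis, and $g(0)=0$.

For the converse, let $\chi$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. In \eqref{eq1.4} take
\[
\varphi_0(x)=-\frac\pi2\operatorname{sgn}(x)\,\chi(|x|)\,\ell'(\log|x|).
\]
This function is Lipschitz. It lies in $\dot H^{1/2}$, because its extension $-\frac\pi2\chi(|z|)\ell'(\log|z|)\cos(\arg z)$ to the upper half plane has finite Dirichlet integral. Thus $u_0\in\mathcal X$, and \eqref{eq1.7} gives the formula for $\mu$.

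By uniqueness $u(-x,t)=\bar u(x,t)$. Hence $\varphi$ is odd, $F(-x,t)=(-1)^k\bar F(x,t)$ and $\beta(0,t)\in\R$. So $M(t)$ commutes with complex conjugation, and $F_\infty(-x)=(-1)^k\bar F_\infty(x)$. It follows that $a_\infty$ is real and that $P$ and $S$ have opposite parities. Therefore $R$ is odd, and $\zeta$ is purely imaginary by \eqref{eq5.4}.
\end{proof}

\section{The backward problem}
We first reduce the ansatz \eqref{eq1.8} to a system of ordinary differential equations.

\begin{lemma}\label{le6.1}
Let $\mu_1>\dots>\mu_k>0$. The map \eqref{eq1.8} solves \eqref{eq1.1} provided that
\begin{equation}\label{eq6.1}
\dot\mu_j=\sum_{l-j\ \mathrm{odd}}\frac{4\mu_j\mu_l\,m_jm_l}{(\mu_j-\mu_l)^2},\qquad m_j:=\prod_{l\ne j}\Big|\frac{\mu_j+\mu_l}{\mu_j-\mu_l}\Big|^{(-1)^{j+l}}.
\end{equation}
\end{lemma}
\begin{proof}
The equation is $u_t/u=\mathcal R$, where
\[
\mathcal R:=-i\im(\bar u\Lambda u)=-\beta/u+\bar\beta u.
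\]
Both sides are rational in $x$, vanish at infinity, and are purely imaginary on $\R$. It therefore suffices to compare their principal parts in the upper half plane.

In that half plane $u$ has simple zeros at $i\mu_j$ for odd $j$, with $u'(i\mu_j)=1/(2i\mu_jm_j)$. It has simple poles at $i\mu_l$ for even $l$, with residues $-2i\mu_lm_l$. Hence
\[
\beta(z)=i\frac d{dz}\sum_{l\ \mathrm{even}}\frac{-2i\mu_lm_l}{z-i\mu_l}=-\sum_{l\ \mathrm{even}}\frac{2\mu_lm_l}{(z-i\mu_l)^2},
\]
and the rational extension of $\bar\beta$ is holomorphic there. So $u_t/u$ and $\mathcal R$ have at most simple poles, located at the points $i\mu_j$. For odd $j$ their residues are $-i\dot\mu_j$ and $-\beta(i\mu_j)/u'(i\mu_j)$. These are equal precisely when \eqref{eq6.1} holds. For even $j$ we apply the same computation to $\bar u=1/u$, under which both sides change sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1.3}]
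Put $\varepsilon_j=\mu_{j+1}/\mu_j$ for $1\le j<k$, $\varepsilon_0=\varepsilon_k=0$ and $\varepsilon=\max_j\varepsilon_j$. When $\varepsilon$ is small, $m_j=1+O(\varepsilon)$, and the terms $l=j\pm1$ dominate in \eqref{eq6.1}. Thus
\begin{equation}\label{eq6.2}
\frac{\dot\mu_j}{\mu_j}=(4+O(\varepsilon))\Big(\frac1{\mu_{j-1}}+\frac{\varepsilon_j}{\mu_j}\Big),
\end{equation}
where the first term in the bracket is absent for $j=1$. Subtracting consecutive equations, we get
\begin{equation}\label{eq6.3}
\frac{\dot\varepsilon_j}{\varepsilon_j}\ge\frac3{\mu_j},\qquad1\le j<k.
\end{equation}

We solve \eqref{eq6.1} backward from data with $\varepsilon(0)$ small. By \eqref{eq6.2} and \eqref{eq6.3}, all $\mu_j$ and $\varepsilon_j$ decrease as $t$ decreases. So $\varepsilon$ remains small, and
\[
\int_t^0\frac{\varepsilon_j}{\mu_j}\,d\tau\le\frac{\varepsilon_j(0)}3.
\]
Then \eqref{eq6.2} shows that $\mu_1$ is bounded away from zero. By induction on $j$, no $\mu_j$ can reach zero in finite time. The solution therefore exists for all $t\le0$.

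By \eqref{eq6.3}, $\varepsilon(t)\le\varepsilon(0)e^{3t/\mu_1(0)}\to0$ as $t\to-\infty$. Integrating \eqref{eq6.2}, we obtain
\[
\log\frac1{\mu_{j+1}(t)}=(4+o(1))\int_t^0\frac{d\tau}{\mu_j(\tau)}.
\]
Finally $\mu_1$ has a positive limit, which we normalize to $1$ by scaling.
\end{proof}

\appendix
\section{Appendix: the local Cauchy problem}
\begin{lemma}\label{lea.1}
For $u_0\in\mathcal X$, equation \eqref{eq1.1} has a unique maximal mild solution on an interval $[0,T)$, locally bounded in $C^\gamma\cap\dot H^{1/2}$. It takes values in $\Sp^1$ and is continuous in $\dot H^{1/2}$. For $0<t<T$ it is smooth, and $u_x,u_t$ are continuous with values in $H^m$ for every $m$. If $T<\infty$, then $\|u_x(t)\|_{L^\infty}$ is unbounded as $t\to T$.
\end{lemma}
\begin{proof}
We may assume $\frac12<\gamma<1$. Let $Y=C^\gamma(\R;\C)\cap\dot H^{1/2}$, where the H\"older norm includes the supremum norm. We have
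\[
\|e(u)\|_{L^\infty}\lesssim\|u\|_{C^\gamma}^2,\qquad\|e(u)\|_{L^1}=\|u\|_{\dot H^{1/2}}^2.
\]
So $u\mapsto e(u)u$ comes from a bounded real-trilinear map $Y^3\to L^2\cap L^\infty$, which commutes with translations. The operator $e^{-t\Lambda}$ is bounded on $Y$, and for $t\le1$ it maps $L^2\cap L^\infty$ into $Y$ with norm $O(t^{-\gamma})$. The contraction principle gives a unique mild solution, continuous in $L^\infty\cap\dot H^{1/2}$, on a time interval depending only on $\|u_0\|_Y$.

For $c\in\R$, the function $u(x+ct,t)$ solves the same integral equation with the semigroup $e^{-t(\Lambda-c\partial_x)}$. All derivatives in $c$ of this semigroup satisfy the same bounds. Hence the fixed point depends smoothly on $c$, and $t^m\partial_x^mu$ is bounded in $Y$ for every $m$. The regularity in time follows from the equation.

The function $w=|u|^2-1$ solves $w_t+\Lambda w=2e(u)w$ with $w(0)=0$, so $w\equiv0$. Then $J$ is nonincreasing, and a bound for $\|u_x\|_{L^\infty}$ controls the norm in $Y$. This gives the last assertion.
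\end{proof}

\section{Appendix: a trace formula}
We use the notation of Section 3, at a fixed time.

\begin{lemma}\label{leb.1}
For every real $\psi\in H^1(\R)$,
\begin{equation}\label{eqb.1}
\sum_j\int_\R\psi D_j\,dx=\int_\R\psi\Big(\frac{\theta_x}{2\pi}-\kappa\Big)dx.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Gamma_\psi$ be the Hankel operator with symbol $\psi$. By \eqref{eq3.3},
\[
\Big|\int\psi D_j\Big|\le\frac{2s_j}{\sigma_j}\Big|\int\psi f_jg_j\Big|\le\frac{2s_j}{\sigma_j}\|\Gamma_\psi f_j\|.
\]
Since $\Gamma_u$ and $\Gamma_\psi$ are Hilbert-Schmidt and $\inf_j\sigma_j>0$, the series in \eqref{eqb.1} converges absolutely and is bounded by $C\|\psi\|_{\dot H^{1/2}}$. Also $\theta_x,\kappa\in L^2$. So both sides of \eqref{eqb.1} are continuous on $H^1$, and we may take $\psi\in C_c^\infty(\R)$.

The operator $X=\bar u\Pi_+u-\Pi_+$ on $L^2(\R)$ has the smooth kernel
\[
X(x,y)=\frac{\bar u(x)u(y)-1}{2\pi i(y-x)},\qquad X(x,x)=\frac{\theta_x(x)}{2\pi}.
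\]
Choose $\chi\in C_c^\infty(\R)$ equal to $1$ on the support of $\psi$. Then $\psi X$ is the product of the two Hilbert-Schmidt operators $\chi(1-\partial_x^2)^{-1}$ and $(1-\partial_x^2)\psi X$. Hence it is of trace class, and
\[
\Tr(\psi X)=\frac1{2\pi}\int_\R\psi\,\theta_x\,dx.
\]
On the other hand, the functions $f_j$, $\bar g_j$ and $\bar h_a$ form an orthonormal basis of $L^2(\R)$. We have $X\bar h_a=\bar h_a$. By \eqref{eq3.2}, the plane spanned by $f_j$ and $\bar g_j$ contains $\bar ug_j$ and is invariant under $X$. On this plane $X$ is the orthogonal projection onto $\bar ug_j$ minus the orthogonal projection onto $f_j$. Computing the trace in this basis, we get
\[
\Tr(\psi X)=\sum_j\int_\R\psi\big(|g_j|^2-|f_j|^2\big)\,dx+\int_\R\psi\kappa\,dx.
\]
This proves \eqref{eqb.1}.
\end{proof}

\end{document}
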